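\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title{\textbf{Classification of singular faces of Monge-Amp\`ere equations with point masses in all dimensions}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Convex solutions of $\det\nabla^2u=1+\sum c_i\delta_{P_i}$ in dimension $n\ge3$ can be singular along polytopes spanned by the masses. We prove that along a maximal singular polytope of any dimension the solution has one of two explicit asymptotic forms, of Pogorelov type or of Lipschitz type. We also prove a J\"orgens-Calabi-Pogorelov theorem in cylinders, which characterizes the singular model solutions without a growth or symmetry assumption. The main tool is a new affine invariant monotonicity formula.
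\end{abstract}

\section{Introduction}

The theorem of J\"orgens \cite{J1}, Calabi \cite{Cal} and Pogorelov \cite{P} says that the entire convex solutions of $\det\nabla^2u=1$ are quadratic polynomials. In 1955, J\"orgens \cite{J2} allowed one singular point in the plane. Finitely many singular points lead to the equation
\be\label{eq:main}
\det\nabla^2u=1+\sum_{i=1}^Nc_i\delta_{P_i},\qquad c_i>0,
\ee
in the Alexandrov sense. Its entire solutions were parametrized by G\'alvez-Mart\'inez-Mira \cite{GMM} for $n=2$, and by Jin-Xiong \cite{JX} for $n\ge3$ using the asymptotics of Caffarelli-Li \cite{CL}. Bao-Xiong-Zhou \cite{BXZ} solved the existence problem in the plane by PDE methods, and so completed a common approach for all $n$.

These results count the solutions, but for $n\ge3$ they do not describe them. In the plane every solution is smooth away from the masses. In higher dimensions one has the following.

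\begin{thm}[Caffarelli \cite{C1,C2}]\label{thm:C}
Let $u$ be a convex solution of \eqref{eq:main} in a convex domain, and let $F$ be the set where $u$ agrees with a supporting affine function. If $F$ is compact and is not a point, then it is a polytope of dimension $k<n/2$ with vertices among the $P_i$.
\end{thm}

We call such an $F$ a \emph{singular face} if it lies in no larger contact set. An entire solution is smooth outside the masses and the singular faces. Mooney \cite{M} and Mooney-Rakshit \cite{MR} showed that singular faces of every dimension $k<n/2$ occur. Their motivation came from the Strominger-Yau-Zaslow conjecture and optimal transport, and \cite{MR} asks how singular structures first appear as the masses vary. The behavior at a mass where $u$ is strictly convex is known from Savin \cite{S} and Huang-Tang-Wang \cite{HTW}. In this paper we determine the behavior along singular faces.

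Write $x=(x',t)\in\R^m\times\R^k$, where $n=m+k$ and $1\le k<m$. For a convex body $F\subset\R^k$, let $\varphi$ be the concave solution of
\be\label{eq:phi}
\det(-\nabla^2\varphi)=\varphi^m,\quad\varphi>0\quad\mbox{in }F^\circ,\qquad\varphi=0\quad\mbox{on }\partial F,
\ee
where $F^\circ$ is the interior. It exists and is smooth in $F^\circ$ by \cite{Le}. It is unique by Zhou \cite{Z} (for $k=1$ this is elementary). If $U$ is the Legendre transform of a solution $V\ge0$ of $\det\nabla^2V=V^k$ in $\R^m$, then $\varphi(t)U(x'/\varphi(t))$ solves $\det\nabla^2u=1$. Our first result is a converse.

\begin{thm}\label{thm:L}
Let $1\le k<m$, and let $u$ be a convex Alexandrov solution of $\det\nabla^2u=1$ in $\R^m\times F^\circ$. Suppose that $u(0,t)\to0$ as $t\to\partial F$, and that $u\to+\infty$ at every boundary point with $x'\ne0$. Then
\[
u(x',t)=\varphi(t)\,U\big(Ax'/\varphi(t)\big)+b\cdot x',
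\]
where $\det A=1$, $b\in\R^m$, and $U$ is the Legendre transform of a radial entire convex solution $V\ge0$ of $\det\nabla^2V=V^k$.
\end{thm}

The zero set of a radial $V$ is empty, a point or a ball. In the last two cases $u$ is singular on $\{0\}\times F$, in the manner of the examples of Pogorelov and Caffarelli; see \cite{C2,CY}. Our main result is that these are the only local models. Put
\[
a=2-\frac{2k}n,\qquad\kappa=\big(a^m(a-1)^{k+1}\big)^{-1/n},\qquad\gamma=\frac{m+1}{k+1}.
\]

\begin{thm}\label{thm:main}
Let $n\ge3$, and let $u$ be a convex solution of \eqref{eq:main} in a convex domain. Suppose that $\{0\}\times F$ is a singular face of dimension $k$, normalized so that $0\in F^\circ$, $u\ge0$, and $u=0$ on the face. Let $K=\partial u(0)\subset\R^m\times\{0\}$. Then there is $\delta>0$ such that one of the following holds as $x'\to0$, locally uniformly for $t\in F^\circ$.
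\begin{itemize}
\item[(i)] $K=\{0\}$, and for some $A$ with $\det A=1$,
\[
u(x',t)=\kappa\,\varphi(t)^{1-a}|Ax'|^a\big(1+O(|x'|^\delta)\big).
\]
\item[(ii)] $K$ is a uniformly convex body in $\R^m$ with $C^{2,\delta}$ boundary, and
\[
u(x',t)=h_K(x')+\frac{1+o(1)}{\gamma-1}\Big(\frac{G_K(x')}{\gamma}\Big)^{\frac1{k+1}}\varphi(t)^{1-\gamma}|x'|^\gamma .
\]
Here $h_K$ is the support function of $K$, and $G_K(x')$ is the Gauss curvature of $\partial K$ at the point with outer normal $x'/|x'|$.
\end{itemize}
\end{thm}

Thus the profile along the face depends on $F$ alone. In case (i) the masses and the boundary data enter the leading term only through $A$.

\begin{rem}\label{rem:occur}
Both cases occur for entire solutions, for every $1\le k<n/2$. If the masses sit at the vertices of a $k$-simplex and are varied, the simplex is always of type (i) at the moment it becomes singular. We prove this at the end of the paper. We make no claim about expansions of $u$ at the relative boundary of $F$.
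\end{rem}

The partial Legendre transform $W(y,t)$ of $u$ in $x'$ satisfies
\be\label{eq:W}
\det(-\nabla_t^2W)=\det\nabla_y^2W,
\ee
and we show that its variables separate to leading order. This reduces both theorems to the obstacle problem $\det\nabla^2V=gV^k$. For that problem we use results of Jin-Tu-Xiong \cite{JTX} and Jin-Mooney-Sen-Tu-Xiong \cite{JMSTX}, stated below.

For $k\ge2$, both sides of \eqref{eq:W} are fully nonlinear. Moreover \eqref{eq:phi} is supercritical, so comparison with multiples of $\varphi$ goes the wrong way. The separation comes instead from a monotonicity formula, Proposition \ref{prop:mono}. It plays the Brunn-Minkowski inequality in $y$ against a Borell-Brascamp-Lieb inequality \cite{B,BL} in the remaining variables. Other monotonicity formulas for Monge-Amp\`ere equations are due to Collins-Tong \cite{CT}, Mooney-Sen \cite{MS} and \cite{JMSTX}. The use of Minkowski's inequality on level sets is taken from \cite{JMSTX}.

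Section 2 contains the monotonicity formula and the proof of Theorem \ref{thm:L}. Theorem \ref{thm:main} is proved in Section 3.

\section{Proof of Theorem \ref{thm:L}}

We assume $0\in F^\circ$ and write $d(t)=\operatorname{dist}(t,\partial F)$. Unless we say otherwise, $c,C>0$ depend only on $n$ and $F$. For the interior theory of Alexandrov solutions we refer to \cite{F}. We use the following facts about convex solutions $V\ge0$ of $\det\nabla^2V=gV^k$ in $\R^m$, where $c\le g\le C$.
\begin{itemize}
\item[(O1)] \cite[Proposition 2.2]{JTX} The Dirichlet problem on a bounded convex domain is solvable for nonnegative continuous convex data.
\item[(O2)] \cite[Lemma 2.5]{JTX} If $0<V\le h$ on an open convex set $O$, then $|O|\le Ch^{(m-k)/2}$. This needs only $\det\nabla^2V\ge cV^k$ and $0\le k<m$.
\item[(O3)] \cite[Theorem 1.1]{JMSTX} If $g\equiv1$, $V$ is entire and $\{V=0\}$ is bounded, then $V$ is radial after a unimodular affine change of variables. If $\{V=0\}=\{0\}$, the radial function is $c_*|y|^{2m/(m-k)}$, with $c_*=c_*(m,k)$.
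\item[(O4)] \cite[Theorem 1.3]{JMSTX} If $g$ is H\"older continuous, $g(0)=1$ and $\{V=0\}=\{0\}$, then $V=c_*|Ay|^{2m/(m-k)}(1+O(|y|^\delta))$ near $0$, with $\det A=1$ and $\delta>0$.
\end{itemize}

\subsection{The partial Legendre transform}

Let $u:\R^n\to(-\infty,\infty]$ be convex, lower semicontinuous and finite near $0$, with $u\le0$ on $\{0\}\times F$. Define
\[
W(y,t)=\sup_{x'}\big(x'\cdot y-u(x',t)\big),\qquad V(y)=\frac{W(y,0)}{\varphi(0)},\qquad K=\{V=0\}.
\]
Then $W$ is convex in $y$, concave in $t$, and nonnegative for $t\in F$. Let $Y=\{V<h_0\}$, with $h_0\le\infty$. Assume that for each $y\in Y$,
\be\label{eq:D}
\begin{gathered}
D_y:=\{u<y\cdot x'\}\ \mbox{ is a bounded open subset of }\R^m\times2F,\\
\det\nabla^2u=1\ \mbox{ in }D_y,\qquad u=y\cdot x'\ \mbox{ on }\partial D_y.
\end{gathered}
\ee
Then $u$ is smooth in $D_y$. Hence $W$ is smooth where it is positive and satisfies \eqref{eq:W} there. Let $f>0$ denote the common value of the two sides. Concavity gives
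\be\label{eq:conc}
W(y,t)\le CV(y)\quad(t\in\R^k),\qquad W(y,t)\ge c\,d(t)V(y)\quad(t\in F).
\ee
Equation \eqref{eq:W} is preserved by the rescalings
\be\label{eq:scale}
\widetilde W(\eta,t)=h^{-1}W(y_0+T\eta,t),\qquad|\det T|=h^{(m-k)/2}.
\ee

\begin{lem}\label{lem:int}
If $0<h=V(y_0)<ch_0$, there is a rescaling \eqref{eq:scale} with $c\le\widetilde V\le C$ on $B_{r_0}$, where $r_0=r_0(n,F)$. For compact $F'\subset F^\circ$, on $B_{r_0}\times F'$ the derivatives of $\widetilde W$ are bounded and $\widetilde W_{\eta\eta}$, $-\widetilde W_{tt}$ are uniformly positive. These bounds depend only on $n,F,F'$ and the order of the derivative.
\end{lem}

\begin{proof}
Let $\Sigma$ be the slice of $D_{y_0}$ at $t=0$. The closure of $D_{y_0}$ contains $\Sigma$ and $\{0\}\times F$, so by convexity $D_{y_0}\subset C\overline\Sigma\times2F$. Choose $S$ with $\det S=h^{n/2}$ so that $S^{-1}\Sigma$ lies between concentric balls of comparable radii. Put $\tilde u=(u(Sx',t)-y_0\cdot Sx')/h$.

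In $\{\tilde u<0\}$ we have $\det\nabla^2\tilde u=1$, and $c\le-\min\tilde u\le C$ by \eqref{eq:conc}. So this set has volume comparable to $1$. Therefore it contains a ball of radius $c$ and lies in $B_C$. For $t\in F'$, \eqref{eq:conc} and Alexandrov's estimate keep the minimum point of $\tilde u(\cdot,t)$ away from the boundary. The interior estimates of Pogorelov and Calabi and the inverse function theorem now give the bounds near $\eta=0$, with $T=hS^{-T}$. Repeating this at nearby points gives them on $B_{r_0}\times F'$.
\end{proof}

We call this the \emph{normalization at $y_0$}. After decreasing $h_0$, the lemma gives
\be\label{eq:V}
cV^k\le\det\nabla^2V\le CV^k,\qquad V^{ab}V_aV_b\le CV\qquad\mbox{in }Y\setminus K,
\ee
where $(V^{ab})=(\nabla^2V)^{-1}$. The second inequality says that $V^\beta$ is convex for some $\beta<1$. So $V$ and $W(\cdot,t)$ have zero gradient on $K$. In particular $\det\nabla^2V=gV^k$ holds across $K$, with $c\le g\le C$.

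\begin{lem}\label{lem:bar}
Let $d_1$ be an affine function of $t$ with $|\nabla d_1|=1$ and $\min_Fd_1=0$. If a normalization satisfies $\widetilde W\le\varepsilon$ on $B_{r_0}\times\{d_1\le0\}$, then $\widetilde W\le\varepsilon+Cd_1$ on $B_{r_0/2}\times\{d_1\ge0\}$.
\end{lem}

\begin{proof}
Fix $\eta_0\in B_{r_0/2}$, and let $t''$ be the coordinates orthogonal to $\nabla d_1$. Put $\omega=d_1+|\eta-\eta_0|^{4m}$ and
\[
b=\varepsilon+\frac{C_1}{\omega_0}\Big(\omega-\omega^{1+1/k}(1+c_1|t''|^2)\Big)\qquad\mbox{on }\{\omega\le\omega_0,\ d_1\ge0,\ t\in2F\}.
\]
For $C_1$ large and $\omega_0$ small, $b\ge\widetilde W_+$ on the boundary of this set. For $c_1$ small, $b$ is concave in $t$, and
\[
\det(-b_{tt})\ge c\,(C_1/\omega_0)^k\omega^{k-1},\qquad b_{\eta\eta}\le C\,(C_1/\omega_0)\,\omega^{1-1/(2m)}I.
\]
At a positive maximum of $\widetilde W-b$, equation \eqref{eq:W} would give $c\le C_1^{m-k}\omega_0^{1/2}$. This is false for small $\omega_0$. So $\widetilde W\le b$, and we take $\eta=\eta_0$.
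\end{proof}

If $W(y,t)\le0$ for all $t\notin F^\circ$ and $y\in Y$, we obtain, after decreasing $h_0$,
\be\label{eq:dV}
c\,d(t)V(y)\le W(y,t)\le C\,d(t)V(y)\qquad\mbox{on }Y\times F.
\ee

From now on, a \emph{solution} is a function $W\not\equiv0$ on $Y\times F$, convex in $y$ and concave in $t$, with the following properties. It solves \eqref{eq:W} smoothly in
\[
M:=(Y\setminus K)\times F^\circ,
\]
and it satisfies \eqref{eq:dV} and the estimates of Lemma \ref{lem:int}. It is \emph{entire} if $Y=\R^m$.

Consider solutions with $h_0\to\infty$ and $V$ locally uniformly bounded in $\R^m$. A subsequence converges locally uniformly on $\R^m\times F$. Suppose the limit of $V$ is unbounded on every line. Then the matrices $T$ of Lemma \ref{lem:int} stay bounded near points where the limit is positive. So the limit is an entire solution, and the convergence is smooth in $M$.

\begin{lem}\label{lem:cpt}
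Let $W$ be a solution with $K$ bounded. Let $h\to0$ if $K=\{0\}$, or $h\to\infty$ if $W$ is entire. For suitable $T_h$, the rescalings $h^{-1}W(T_hy,t)$ converge along subsequences to entire solutions with zero set $\{0\}$.
\end{lem}

\begin{proof}
Let $S_h=\{V<h\}$, a bounded set. In either case $S_h\setminus K$ contains an open convex set of volume at least $c|S_h|$. So $|S_h|\le Ch^{(m-k)/2}$ by (O2). By Lemma \ref{lem:int}, each point of $\partial S_h$ is the center of an ellipsoid in $S_{2h}$ of volume $ch^{(m-k)/2}$. It follows that $S_h+c(S_{2h}-S_{2h})\subset S_{2h}$. Together with convexity this gives $(1+c)S_h\subset S_{2h}\subset3S_h$. Choose $T_h$ with $B_c\subset T_h^{-1}S_h\subset B_C$, and iterate these inclusions.
\end{proof}

\subsection{The monotonicity formula}

In this subsection $W$ is an entire solution with $K=\{0\}$. Since $V^\beta$ is convex, $V$ is superlinear. On $M$ put
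\[
x'=W_y,\qquad u=x'\cdot y-W>0,\qquad\zeta=(W_t,\,W-t\cdot W_t),\qquad\ud\mu=f\,\ud y\,\ud t .
\]
We use two other descriptions of $M$.

First, $(x',t)\in(\R^m\setminus\{0\})\times F^\circ$ are global coordinates. In them $u$ is convex and $\ud\mu=\ud x'\ud t$.

Second, $\zeta$ is the coefficient vector of the tangent plane of $W(y,\cdot)$ at $t$. It ranges over the cone $\mathcal C=\{\zeta:\zeta\cdot(t,1)>0\mbox{ on }F\}$. The points of $M$ with a given $\zeta=(\zeta',\tau)$ correspond to the boundary of the convex body
\[
K_\zeta=\{y:\ W(y,t)\le\zeta\cdot(t,1)\ \mbox{ for all }t\in F\}.
\]
By \eqref{eq:dV}, $\{CV\le\tau\}\subset K_\zeta\subset\{cV\le\tau\}$. The body $K_\zeta$ is a sublevel set of $y\mapsto\max_t(W-\zeta'\cdot t)$, whose gradient is $x'$. The coarea formula gives
\be\label{eq:coarea}
\ud\mu=\ud y\,\ud\zeta'=|x'|^{-1}\,\ud\mathcal H^{m-1}|_{\partial K_\zeta}\,\ud\zeta.
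\ee
Let $H(\cdot,\zeta)$ be the support function of $K_\zeta$, and let $\rho(\zeta)=|K_\zeta|^{1/m}$. At each point of $M$,
\be\label{eq:H}
H(x',\zeta)=x'\cdot y=u+W,\qquad\zeta\cdot\nabla_\zeta H(x',\zeta)=W.
\ee

We now define two exhaustions of $M$. The first is
\[
\mathcal A_r=\{\rho(\zeta)<r\},\qquad P(r)=\int_{\mathcal A_r}W\,\ud\mu.
\]
For the second, let
\[
\cN(e,R)=\int_F\int_0^\infty\big(R\varrho-u(\varrho e,t)\big)_+\varrho^{m-1}\,\ud\varrho\,\ud t,\qquad e\ne0,\ R>0.
\]
The quotient $u(\varrho e,t)/\varrho$ increases strictly from $0$ to $\infty$ with $\varrho$. The sets $\{u<R|x'|\}$ are bounded. Hence $\cN$ is positive and finite, and $\cN$ and $\partial_R\cN>0$ are continuous. For $\Lambda>0$ define $R(e)=R_\Lambda(e)$ by
\[
R(e)^m\,\cN(e,R(e))=\Lambda .
\]
This function is $1$-homogeneous in $e$. Define $\ell=\ell(\Lambda)$ by $\ell^{-m}=\int_{\mathbb S^{m-1}}R^{-m}$, and set
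\[
\mathcal B_\ell=\{u<R(x')\},\qquad\Pi(\ell)=\int_{\mathcal B_\ell}W\,\ud\mu .
\]
Both $P$ and $\Pi$ are increasing $C^1$ bijections of $(0,\infty)$. Let $r(p)$ and $\ell(p)$ be their inverses, and put $\alpha_0=m(n+2)/(m-k)$.

\begin{prop}\label{prop:mono}
The function
\[
\cQ(p)=r(p)\,\ell(p)^{-1/\gamma}\,p^{-(1-1/\gamma)/\alpha_0}
\]
is nonincreasing. If it is constant, then $W=c_*\varphi(t)|Ay|^{2m/(m-k)}$ with $\det A=1$.
\end{prop}

We need a differential form of the Borell-Brascamp-Lieb inequality. Its proof follows the transport method of \cite{CNV}.

\begin{lem}\label{lem:BBL}
Suppose $\cN(e,1)=\cN(\tilde e,1)=\Lambda$, and let $\zeta$ be evaluated at $(x',t)=(\varrho e,t)$. Then
\[
\iint_{\{u(\varrho e,t)<\varrho\}}\big(H(\tilde e,\zeta)-1\big)\varrho^m\,\ud\varrho\,\ud t\le m\Lambda .
\]
\end{lem}

\begin{proof}
Use the coordinates $s=(t,1)/\varrho$ on the open cone over $F$, and let $\sigma=1/\varrho$ be the last coordinate. Then $\ud\nu:=\varrho^m\ud\varrho\,\ud t=\sigma^{-n-2}\ud s$. Put $w(s)=(1-u(\varrho e,t)/\varrho)_+$, and define $\tilde w$ from $\tilde e$ in the same way. Then $\int w\,\ud\nu=\int\tilde w\,\ud\nu=\Lambda$, and $\nabla w=\zeta$ on $\{w>0\}$. By \eqref{eq:dV}, $u(\varrho e,t)\to\infty$ as $t\to\partial F$. So $\{w>0,\ \sigma\le L\}$ is relatively compact in the cone for each $L$.

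If $y\in K_\zeta$, then $\tilde\varrho\tilde e\cdot y\le u(\tilde\varrho\tilde e,\tilde t)+\zeta\cdot(\tilde t,1)$ for all $\tilde\varrho,\tilde t$. Therefore
\be\label{eq:young}
H(\tilde e,\zeta)-1\le\zeta\cdot\tilde s-\tilde w(\tilde s)\qquad\mbox{whenever }\tilde w(\tilde s)>0 .
\ee
Let $\Phi$ be the Brenier map from $w\nu$ to $c_L\tilde w\chi_{\{\sigma<L\}}\nu$. Here $c_L$ makes the masses equal, and $c_L\to1$ as $L\to\infty$. The map $\Phi$ is bounded. Put $\lambda=\sigma(\Phi)/\sigma$. The Jacobian equation reads $c_L\tilde w(\Phi)/w=\lambda^{n+2}/\det\nabla\Phi$ almost everywhere. Apply the arithmetic-geometric mean inequality to this number, the $k+1$ eigenvalues of $\nabla\Phi$, and $m$ copies of $1$. This gives
\[
(n+2)\lambda\le\operatorname{div}\Phi+c_L\tilde w(\Phi)/w+m .
\]
The distributional divergence of $\Phi$ dominates the pointwise one. Integration by parts yields
\[
\int\nabla w\cdot\Phi\,\ud\nu\le\int w\big((n+2)\lambda-\operatorname{div}\Phi\big)\ud\nu\le c_L\int_{\{w>0\}}\tilde w(\Phi)\,\ud\nu+m\Lambda .
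\]
A cutoff at large $\sigma$ costs nothing here, because $w$ and $\Phi$ are bounded and $\nu(\{w>0\})<\infty$. Use \eqref{eq:young} with $\tilde s=\Phi(s)$, and let $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mono}]
\emph{Step 1: the growth of $P$.} By \eqref{eq:coarea} and \eqref{eq:H}, the integrals of $W/|x'|$ and $(u+W)/|x'|$ over $\partial K_\zeta$ are $\zeta\cdot\nabla\rho^m$ and $m\rho^m$. Integrating along the rays of $\mathcal C$, we find $P(r)=(k+1)\int_{\mathcal C}(r^m-\rho^m)_+\ud\zeta$. Hence
\be\label{eq:P}
rP'(r)=(n+1)P(r)+(k+1)\int_{\mathcal A_r}u\,\ud\mu .
\ee

\emph{Step 2: the growth of $\Pi$.} Let
\[
N=\int(R(x')-u)_+\ud\mu=\int_{\mathbb S^{m-1}}\cN(e,R(e))=\Lambda\ell^{-m}.
\]
Since $W=\varrho^2\partial_\varrho(u/\varrho)$ along rays in $x'$, integration by parts gives $\Pi=(m+1)N$.

Put $X(e)=R\,\partial_R\cN/\cN$. Its mean for the probability density $\cN/N$ on the sphere is $\bar X=1+N^{-1}\int_{\mathcal B_\ell}u\,\ud\mu$. The definition of $R$ gives $\ud\log R/\ud\log\Lambda=1/(X+m)$. So $\ud\log N/\ud\log\Lambda$ is the mean of $X/(X+m)$, which is at most $\bar X/(\bar X+m)$ by Jensen's inequality. Since $N=\Lambda\ell^{-m}$, this means $\ud\log N/\ud\log\ell\le\bar X$. That is,
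\be\label{eq:Pi}
\ell\,\Pi'(\ell)\le\Pi(\ell)+(m+1)\int_{\mathcal B_\ell}u\,\ud\mu .
\ee
Equality holds only if $X$ is constant on the sphere.

\emph{Step 3: comparison of the two exhaustions.} We claim that
\be\label{eq:key}
P(r)=\Pi(\ell)\quad\Longrightarrow\quad\int_{\mathcal A_r}u\,\ud\mu\ge\int_{\mathcal B_\ell}u\,\ud\mu,
\ee
with equality only if $\mathcal A_r=\mathcal B_\ell$ up to a null set.

Let $\mathcal B=\mathcal B_\ell$ and $\ud\varpi=R(x')\,\ud\mu$. Choose $r_1$ so that $\mathcal A=\mathcal A_{r_1}$ has $\varpi(\mathcal A)=\varpi(\mathcal B)$. Since $\mathcal A$ is a sublevel set of $\rho$, and $\mathcal B$ is a sublevel set of $u/R$,
\be\label{eq:bath}
\int_{\mathcal A}\rho\,\ud\varpi\le\int_{\mathcal B}\rho\,\ud\varpi,\qquad\int_{\mathcal A}u\,\ud\mu\ge\int_{\mathcal B}u\,\ud\mu .
\ee
The second inequality is strict unless $\mathcal A=\mathcal B$ almost everywhere.

Let $Z$ be the convex body with support function $h_Z=\int_{\mathcal B}H(\cdot,\zeta)\,\ud\varpi$. By the Brunn-Minkowski inequality \cite{Sch} and \eqref{eq:bath},
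\be\label{eq:BM}
|Z|^{1/m}\ge\int_{\mathcal B}\rho\,\ud\varpi\ge\int_{\mathcal A}\rho\,\ud\varpi .
\ee
Write $x'=\varrho e$ with $R(e)=1$. Then $\cN(e,1)=\Lambda$ and $\ud\varpi=\varrho^m\ud\varrho\,\ud t\,\ud\varsigma(e)$, where $\varsigma$ has total mass $\ell^{-m}$. Integrating Lemma \ref{lem:BBL} in $e$ gives $h_Z(\tilde e)\le\varpi(\mathcal B)+mN$ whenever $R(\tilde e)=1$. We have $\varpi(\mathcal B)=N+\int_{\mathcal B}u\,\ud\mu$ and $\Pi=(m+1)N$. Hence
\be\label{eq:hZ}
h_Z\le R\int_{\mathcal B}(u+W)\,\ud\mu .
\ee
Minkowski's first inequality for $K_\zeta$ and $Z$ says that
\[
|Z|^{1/m}\int_{\partial K_\zeta}\frac{x'\cdot y}{|x'|}\le\rho(\zeta)\int_{\partial K_\zeta}\frac{h_Z(x')}{|x'|}.
\]
Integrate over $\{\rho<r_1\}$ and use \eqref{eq:hZ}:
\[
|Z|^{1/m}\int_{\mathcal A}(u+W)\,\ud\mu\le\int_{\mathcal A}\rho\,\ud\varpi\cdot\int_{\mathcal B}(u+W)\,\ud\mu .
\]
By \eqref{eq:BM}, $\int_{\mathcal A}(u+W)\ud\mu\le\int_{\mathcal B}(u+W)\ud\mu$. With \eqref{eq:bath} this gives $P(r_1)\le\Pi(\ell)$. So $r\ge r_1$, and \eqref{eq:key} follows from \eqref{eq:bath}.

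\emph{Step 4: monotonicity.} At a common value $p$, let $\alpha=rP'/P$ and $\alpha'=\ell\Pi'/\Pi$. Steps 1--3 give $\alpha-n-1\ge(\alpha'-1)/\gamma$. The number $\alpha_0$ satisfies $\alpha_0-n-1=(\alpha_0-1)/\gamma$. Therefore $\alpha\ge(1-1/\gamma)\alpha_0+\alpha'/\gamma$. Since $\gamma>1$, the convexity of $x\mapsto1/x$ gives
\[
\frac{\ud\log\cQ}{\ud\log p}=\frac1\alpha-\frac1{\gamma\alpha'}-\frac{1-1/\gamma}{\alpha_0}\le0 .
\]

\emph{Step 5: rigidity.} If $\cQ$ is constant, all these inequalities are equalities. So $\alpha=\alpha'=X=\alpha_0$, and $\mathcal A_{r(p)}=\mathcal B_{\ell(p)}$ almost everywhere. Thus $R_\Lambda=\ell\hat R$ for a fixed function $\hat R$, the ratio $r/\ell$ is constant, and $u=c_1\rho(\zeta)\hat R(x')$ on $M$. By \eqref{eq:H},
\[
H(e,\zeta)-\zeta\cdot\nabla_\zeta H(e,\zeta)=c_1\rho(\zeta)\hat R(e).
\]
Since $V$ is superlinear, $H(e,\lambda\zeta)=o(\lambda)$ as $\lambda\to\infty$. Integrating along rays, we see that $H(e,\zeta)$ is $\hat R(e)$ times a function of $\zeta$.

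So the $K_\zeta$ are dilates of one convex body. Hence $W$ depends on $y$ only through the gauge of that body. Also $H$ is a constant multiple of $\rho\hat R$, so $u/(u+W)$ is constant and $W$ is homogeneous in $y$. Therefore $W$ is the product of a function of $y$ and a function of $t$. By \eqref{eq:W} and uniqueness for \eqref{eq:phi}, $W=\varphi V$ with $\det\nabla^2V=V^k$. Now apply (O3).
\end{proof}

\begin{prop}\label{prop:point}
Every entire solution with $K=\{0\}$ is $c_*\varphi(t)|Ay|^{2m/(m-k)}$, with $\det A=1$.
\end{prop}

\begin{proof}
The rescaling \eqref{eq:scale} with $y_0=0$ replaces $\cQ(p)$ by $\cQ(h^{(n+2)/2}p)$. The formulas for $P$ and $\Pi$ in Steps 1 and 2 show that $\cQ$ is continuous under the convergence in Lemma \ref{lem:cpt}. By monotonicity, the limits as $h\to0$ and as $h\to\infty$ have constant $\cQ$. Both therefore have the stated form, and so the same value of $\cQ$. Thus $\cQ$ is constant for $W$ itself.
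\end{proof}

\subsection{The rate of separation}

For a solution $W$, put $E(y)=\max_{t\in F}|W(y,t)-\varphi(t)V(y)|$.

\begin{lem}\label{lem:comp}
Let $O\Subset Y$ be open and convex. Let $\hat V$ be given by (O1), with $\det\nabla^2\hat V=\hat V^k$ in $O$ and $\hat V=V$ on $\partial O$. Then $|W-\varphi\hat V|\le\max_{\partial O}E$ on $O\times F$.
\end{lem}

\begin{proof}
Extend $f$ continuously by $0$ for $y\in K$. Suppose $W-\lambda\varphi\hat V$, with $0<\lambda<1$, has a positive interior maximum. Comparing separately in $t$ and in $y$ gives
\[
\lambda^k\varphi^m\hat V^k\le f\le\lambda^m\varphi^m\hat V^k
\]
at that point, while $f>0$. This is impossible because $m>k$.

Suppose $\lambda\varphi\hat V-W$, with $\lambda>1$, has a positive interior maximum. Comparison in $y$ gives $f\ge\lambda^m\varphi^m\hat V^k>0$, so $y\notin K$. Comparison in $t$ then gives $f\le\lambda^k\varphi^m\hat V^k$, again a contradiction. Let $\lambda\to1$.
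\end{proof}

\begin{prop}\label{prop:rate}
There is $\delta>0$ with the following property. Let $W$ be a solution whose sets $\{V\le h\}$, $h<h_0$, are compact.
\begin{itemize}
\item[(a)] If $E=o(V)$ as $V\to0$, then $E=O(V^{1+\delta})$ as $V\to0$.
\item[(b)] If $W$ is entire and $E=o(V)$ as $V\to\infty$, then $E=O(V^{-\delta})$ as $V\to\infty$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: linearization.} Take normalizations $\widetilde W_j$ with $\widetilde E_j\le C\varepsilon_j$ on $B_{r_0}$, where $\varepsilon_j\to0$. Let $\hat V_j$ be given by Lemma \ref{lem:comp} on $B_{r_0}$. Then $w_j=(\widetilde W_j-\varphi\hat V_j)/\varepsilon_j$ is bounded. Since $\hat V_j-\widetilde V_j\to0$ uniformly, the $\hat V_j$ are uniformly smooth and uniformly convex in smaller balls.

Let $\chi$ be concave, with $\det(-\nabla^2\chi)=1$ in $F^\circ$ and $\chi=0$ on $\partial F$. We claim that
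\[
|w_j|\le C_1|\eta-\eta_0|^2+C_2\chi\quad\mbox{on }B_{r_0/4}(\eta_0)\times F,\qquad\eta_0\in B_{r_0/2}.
\]
A large $C_1$ makes this true on the boundary. At an interior positive maximum of $w_j$ minus the right side, the $\eta$-Hessians give $\tilde f_j^{1/k}\le\hat V_j\varphi^{m/k}+C(C_1)\varepsilon_j$. The $t$-Hessians and the superadditivity of $\det^{1/k}$ give $\tilde f_j^{1/k}\ge\hat V_j\varphi^{m/k}+C_2\varepsilon_j$. This is impossible for large $C_2$. The bound for $-w_j$ is proved in the same way, with both inequalities reversed and $\varepsilon_j$ replaced by $-\varepsilon_j$.

So $|w_j|\le C\chi$ on $B_{r_0/2}\times F$. By interior elliptic estimates, a subsequence converges uniformly there. Its limit $w$ vanishes for $t\in\partial F$ and solves
\be\label{eq:lin}
VV^{ab}w_{ab}=\mathcal Sw,\qquad\mathcal Sw:=-\varphi\,\mathrm{tr}\big(G^{-1}\nabla_t^2w\big),\qquad G=-\nabla^2\varphi .
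\ee
Here $V=\lim\widetilde V_j$ solves $\det\nabla^2V=V^k$.

\emph{Step 2: a spectral gap.} The operator $\mathcal S$ is symmetric on $\mathcal H=L^2(F,\varphi^{m-1}\ud t)$, with form $\int\operatorname{cof}G(\nabla w,\nabla w)\,\ud t$. We use its Friedrichs extension. Suppose $w$ is smooth in $F^\circ$, tends to $0$ at $\partial F$, and has $\mathcal Sw\in\mathcal H$. Then $w$ lies in the domain, as one sees by testing with truncations of $w$. In particular $\varphi$ is an eigenfunction, with $\mathcal S\varphi=k\varphi$.

For $w=\varphi b$ with compact support, the form equals $k\|w\|^2+\int\varphi^{m+2}G^{-1}(\nabla b,\nabla b)\,\ud t$. The Hessian of $-\log\varphi^{m+1}$ is at least $(m+1)G/\varphi$. By the Brascamp-Lieb variance inequality \cite{BL}, the last integral is at least $(m+1)\|w^\perp\|^2$. Here $w^\perp$ is the component of $w$ orthogonal to $\varphi$. So $\mathcal S\ge n+1$ on $\varphi^\perp$.

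It follows that $\bar e(\eta)=\|w^\perp(\eta,\cdot)\|$ satisfies
\be\label{eq:sub}
VV^{ab}\bar e_{ab}\ge(n+1)\bar e\qquad\mbox{in the viscosity sense on }\{\bar e>0\}.
\ee
Indeed, test \eqref{eq:lin} in $\eta$ and apply the spectral projection of $\mathcal S$ onto $[n+1,L]$. The projected function solves \eqref{eq:lin} with $\mathcal S$ bounded, so it is smooth in $\eta$, and its norm satisfies \eqref{eq:sub}. As $L\to\infty$, these norms increase to $\bar e$ locally uniformly.

\emph{Step 3.} Let $q=1+\delta$ in case (a) and $q=-\delta$ in case (b). By \eqref{eq:V}, we can fix $\delta$ so that the limit $V$ satisfies
\be\label{eq:super}
VV^{ab}\omega_{ab}\le(m+\tfrac12)\omega\qquad\mbox{for }\omega=V^q\mbox{ and for }\omega=V .
\ee
Work in $\{0<V\le h\}$ in case (a), and in $\{V\ge h\}$ in case (b). Put $\omega_\epsilon=V^q+\epsilon V$, and let $e(y)=\|W(y,\cdot)^\perp\|\le CE(y)$. By hypothesis, $E/\omega_\epsilon$ and $e/\omega_\epsilon$ attain their maxima $E_\epsilon$ and $e_\epsilon$.

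Suppose $E/V^q$ is unbounded. Then $E_\epsilon\to\infty$ as $\epsilon\to0$, and at the maximum points $V\to0$ in case (a) and $V\to\infty$ in case (b). Apply Step 1 at these points, with $\varepsilon_j=E/V$. The limit satisfies $\max_t|w(0,t)-\varphi(t)w(0,0)/\varphi(0)|=1$, so $\bar e(0)>0$. Hence, along a subsequence, $E_\epsilon\le C'e_\epsilon$ for some constant $C'$.

We may therefore apply Step 1 at the maximum points of $e/\omega_\epsilon$, with $\varepsilon_j=e/V$. Now $\bar e(0)=1$, and $\bar e$ is touched from above at $0$ by a convex combination of $V^q$ and $V$. This contradicts \eqref{eq:sub} and \eqref{eq:super}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:L}]
Extend $u$ as a lower semicontinuous convex function on $\R^n$. Each closed convex set $\{u\le y\cdot x'+1\}$ contains $\{0\}\times F$. If it were unbounded, it would contain a point $(x',t)$ with $x'\ne0$ and $t\in\partial F$, where $u=+\infty$. So it is bounded, and \eqref{eq:D} holds with $Y=\R^m$. Also $W\le0$ for $t\notin F^\circ$. Thus $W$ is an entire solution, and $V$ is coercive.

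Lemma \ref{lem:cpt} and Proposition \ref{prop:point} give $E=o(V)$ at infinity. By Proposition \ref{prop:rate}, $E=O(V^{-\delta})$. Lemma \ref{lem:comp} on $\{V<h\}$ then gives $E=O(h^{-\delta})$ throughout this set. Letting $h\to\infty$, we get $W=\varphi V$ and $\det\nabla^2V=V^k$. Apply (O3) and invert the Legendre transform.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

By Theorem \ref{thm:C}, $F$ is a polytope and $k<m$. Restrict $u$ to a small compact convex neighborhood of $\{0\}\times F$ which contains no masses off the face, and set $u=+\infty$ elsewhere. Then $\{V=0\}$ is the set $K$ of the theorem.

By maximality, $\{u=y\cdot x'\}=\{0\}\times F$ for each $y\in K$. So the sets $\{u\le y\cdot x'+z\cdot t+\epsilon\}$ lie in arbitrarily small neighborhoods of the face when $\operatorname{dist}(y,K)$, $|z|$ and $\epsilon$ are small. The sets $D_y$ miss the face and therefore contain no masses. Hence \eqref{eq:D} holds for small $h_0$.

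\subsection{The boundary condition}

\begin{lem}\label{lem:zero}
If $V(y)$ is small, then $W(y,t)\le0$ for $t\notin F^\circ$. Thus $W$ is a solution in the sense of Section 2.
\end{lem}

\begin{proof}
By concavity it suffices to consider $t\in\partial F$. Suppose that $W(y_j,t_j)>0$, where $h=V(y_j)\to0$ and the $t_j$ lie on a fixed facet $\{d_1=0\}$. Normalize at $y_j$. The sets $D_y$ lie in $\{d_1>-o(1)\}$. So Alexandrov's estimate gives $\widetilde W\le o(1)$ on $B_{r_0}\times\{d_1\le0\}$. By Lemma \ref{lem:bar}, $\widetilde W\le o(1)+C_0d_1$ on $B_{r_0/2}\times\{d_1\ge0\}$. Define
\[
v(\eta,z)=\sup_t\big(\widetilde W(\eta,t)-zd_1(t)\big),\qquad C_0<z<2C_0 .
\]
Since $\widetilde W(\cdot,t_j)$ is convex, $v>0$ for $\eta$ in a half ball of $B_{r_0/2}$.

For such $\eta$, the number $v(\eta,z)$ is the depth of the section $\{\tilde u<\eta\cdot x'-zd_1\}$. In the original variables this section misses the face and lies in an $o(1)$ neighborhood of it. Two things follow. First, $v\le o(1)$. Second, $\tilde u$ is smooth in the section, whose width in the directions $t''$ is bounded. By the interior estimates, $\tilde u_{t''t''}\ge cvI$ at its lowest point.

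Up to a linear function, $v$ is a restriction of the full Legendre transform of $\tilde u$. Jacobi's identity for complementary minors gives
\[
\det\nabla^2_{(\eta,z)}v=\det\tilde u_{t''t''}\ge cv^{k-1}.
\]
So $0<v\le o(1)$ on a ball of fixed size. This contradicts (O2) in dimension $m+1$.
\end{proof}

Next we show that \emph{$K$ is a point or a strictly convex body}. Pogorelov's estimate in $D_y$ reads
\be\label{eq:Pog}
(y\cdot x'-u)\,u_{\xi\xi}\le C\sup_{D_y}|\partial_\xi(u-y\cdot x')|^2 .
\ee
Let $q\in K$ have outer unit normal $e_1$, and take $y=q+\epsilon e_1$. For $e$ near $e_1$ and $\varrho$ small, $y\cdot\varrho e-u(\varrho e,0)\ge\epsilon\varrho/2$. So the convex functions $e\mapsto u(\varrho e,0)/\varrho$ have uniformly bounded Hessians near $e_1$. Their limit $h_K$ is therefore differentiable away from the origin. This means that every exposed face of $K$ is a point.

If $K$ is a point, Lemma \ref{lem:cpt} and Proposition \ref{prop:point} give
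\be\label{eq:small}
E=o(V)\qquad\mbox{as }V\to0 .
\ee
We now prove \eqref{eq:small} when $K$ has interior points.

\subsection{Blow-ups at the boundary of $K$}

Write $y=(y_1,y'')$ and $x'=(x_1,x'')$. Suppose that $0\in\partial K$ and
\[
K\cap\{y_1\ge-\lambda_0\}=\{-\lambda_0\le y_1\le-\psi(y'')\},
\]
where $\psi$ is convex and positive away from $0$. For $\lambda\le\lambda_0$, choose a symmetric $S_\lambda>0$ such that $S_\lambda^{-1}\{\psi\le\lambda\}$ lies between concentric balls of dimensional radii. Let $W^\lambda$ be the rescaling \eqref{eq:scale} with $y_0=0$ and $T=\operatorname{diag}(\lambda,S_\lambda)$. We need two more results of \cite{JTX}.
\begin{itemize}
\item[(O5)] \cite[Theorem 1.4]{JTX} For some $\delta>0$, we have $B_c\subset\{\psi^\lambda\le1\}\subset B_C$ and $c|y''|^{1+1/\delta}\le\psi^\lambda\le C|y''|^{1+\delta}$ on this set. Moreover $c\operatorname{dist}(\cdot,K^\lambda)^{1+1/\delta}\le V^\lambda\le C\operatorname{dist}(\cdot,K^\lambda)^{1+\delta}$ in $B_c$.
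\item[(O6)] \cite[Theorem 1.5]{JTX} If $g$ is H\"older continuous, then near $0$ the function $\psi$ is $C^{2,\delta}$ and uniformly convex.
\end{itemize}
By (O5), there is $\delta_1>0$ such that, for $L\ge1$ and $L\lambda\le\lambda_0$,
\be\label{eq:S}
\|S_{L\lambda}^{-1}S_\lambda\|\le CL^{-\delta_1},\qquad\|S_\lambda^{-1}S_{L\lambda}\|\le CL^{1-\delta_1}.
\ee
Apply (O5) at the scales $L\lambda$. It follows that as $\lambda/\lambda_0\to0$, subsequences of $W^\lambda$ converge to entire solutions with $K=\{y_1\le-\psi(y'')\}$, where $\psi$ is finite, superlinear and positive away from $0$. We call such solutions \emph{parabolic}. For a parabolic solution, the whole family $\{W^\lambda\}_{\lambda>0}$ is precompact, and its limits are parabolic.

\begin{prop}\label{prop:par}
A parabolic solution has the form
\[
W=c_A\,\varphi(t)\big(y_1+\tfrac12y''\cdot Ay''\big)_+^{(m+1)/(m-k)},
\]
where $A>0$ and $c_A$ is determined by $\det A$.
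\end{prop}

\begin{proof}
Constants in this proof may depend on $W$, but not on the rescaling $W^\lambda$.

\emph{Step 1: coordinates.} If the first component of $e$ is positive, the convex set $\{V\le C+e\cdot y\}$ is bounded. Indeed, $V^\beta$ is convex, so $V$ would vanish along any recession direction. That direction would then be $-e_1$, which is impossible. By precompactness the bound is uniform over the rescalings and over compact sets of $e$.

Define $x',u,\zeta=(\zeta',\tau)$ and $K_\zeta$ as in Section 2.2. Now $x_1>0$ on $M$ and $K_\zeta=\{y_1\le-w(y'',\zeta)\}$, and $(y'',\zeta)\in\R^{m-1}\times\mathcal C$ are coordinates on $M$. The function $w$ is convex, $w\le\psi$, and $w\to\psi$ as $\zeta\to0$.

The graph of $-w$ is the graph of the full Legendre transform of $u$, seen from the direction $e_1$. Put $\theta=x''/x_1$, $s=(t,1)/x_1$ and $\sigma=1/x_1=-w_\tau$. Then
\[
\nabla w=(\theta,-s),\qquad\det\nabla^2w=\sigma^{n+2}.
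\]
The Legendre transform of $w$ is $w^*=u/x_1$, and $\det\nabla^2w^*=\sigma^{-n-2}$.

The linearized operator $\cL=w^{ij}\partial_{ij}+(n+2)x_1\partial_\tau$ equals $(w^*)^{ij}\partial_{ij}$ in the dual variables. It satisfies
\[
\cL\sigma=0,\qquad\cL(w+\tau)=(n+2)x_1-2 .
\]
The expression $(\det\nabla^2w)^{1/n}-\sigma^{(n+2)/n}$ is concave in $w$. So second differences and pure second derivatives of $w$ in $y''$ are subsolutions of $\cL$. So are the pure second derivatives of $w^*$ in $\theta$. The use of such level set equations goes back to Savin \cite{S}.

\emph{Step 2: a barrier.} For any rescaling and $L\ge1$, let
\[
U_L=\{\tau+w\le L\}\subset M,\qquad Z_L=U_L\cap\{x_1\ge2/(n+2)\}.
\]
On $U_L$, the variables $y$ and $\tau$ are bounded by Step 1. Also $x_1\to0$ as $t\to\partial F$ or $y\to K$. So $Z_L$ is compact in $M$, uniformly over the rescalings.

The function $\Theta=\tau+w+u(e_1,0)$ is nonnegative. It is at most $C$ on $U_1$ and at least $L$ on $\{\tau+w=L\}$, and $\cL\Theta\le0$ on $U_L\setminus Z_L$. Let $q$ be a subsolution which is bounded on $U_L$. Compare $q-\epsilon\sigma$ with an affine function of $\Theta$, and let $\epsilon\to0$. This gives
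\be\label{eq:ph}
\sup_{U_1}q\le\sup_{Z_L}q+\frac CL\Big(\sup_{U_L}q-\sup_{Z_L}q\Big).
\ee
By \eqref{eq:S}, the height $h$ of the rescaling with $\lambda=L$ is at least $L$ when $L$ is large. So $U_L$ is contained in the set $U_1$ of that rescaling. In particular, the sets $U_1$ of $W^\lambda$ exhaust $M$ as $\lambda\to\infty$.

\emph{Step 3: second derivative bounds.} We claim that, for every rescaling,
\be\label{eq:two}
\nabla_{y''}^2w\le CI,\qquad\nabla_\theta^2w^*\le CI\qquad\mbox{on }U_1 .
\ee

For the first bound, let $q$ be the second difference quotient of $w$ in a unit direction of $y''$, with small step $\epsilon$. Let $m_j$ be its supremum on the set $U_1$ of the further rescaling by $L^j$. Apply \eqref{eq:ph} in that rescaling. The interior estimates on $Z_L$ and \eqref{eq:S} give
\[
m_j\le C_LL^{j(1-2\delta_1)}+CL^{-1}m_{j+1}.
\]
The local Lipschitz bound for $w$ in $y''$ gives $m_j\le CL^{j(1-\delta_1)}/\epsilon$. Fix $L$ large and iterate. We obtain a bound for $m_0$ which is independent of $\epsilon$.

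For the second bound, note that $w^*\le\theta\cdot y''+y_1\le C_1$ on $U_1$. Consider $D=\{u<2C_1x_1\}$. We have $u\ge x'\cdot\bar y-C\,d(t)V(\bar y)$ for every $\bar y$, and therefore $|x'|\le Cd(t)$ in $D$. We also have $w^*\ge\psi^*(\theta)$, so $\theta$ is bounded in $D$. Then
\[
c\,dV\le W\le x'\cdot y=x_1(y_1+\theta\cdot y'')
\]
shows that $V\le C(y_1+\theta\cdot y'')$. By Step 1, $y=\nabla_{x'}u$ is bounded in $D$. Now \eqref{eq:Pog} bounds $\nabla^2_\theta w^*=x_1\nabla^2_{x''}u$ on $U_1$. This proves \eqref{eq:two}.

In the original variables, \eqref{eq:two} reads $\nabla^2_{y''}w\le C\lambda S_\lambda^{-2}$ and $\nabla^2_\theta w^*\le C\lambda^{-1}S_\lambda^2$. Evaluating both at one fixed point of $M$, we see that $S_\lambda$ is comparable to $\lambda^{1/2}I$ for large $\lambda$. Hence both Hessians are bounded on all of $M$. We may take $S_\lambda=\lambda^{1/2}I$ for large $\lambda$, and this rescaling leaves the two Hessians unchanged.

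\emph{Step 4: $w$ is quadratic in $y''$.} Let $q$ be $w_{\xi\xi}$ or $w^*_{\xi\xi}$, for a direction $\xi\in\R^{m-1}$. Apply \eqref{eq:ph} to $W^\lambda$, with $C/L\le1/2$. As $\lambda\to\infty$, the supremum of $q$ over $Z_L$ tends to $\sup_Mq$. By the strong maximum principle, the corresponding derivative of any limit is identically $\sup_Mq$.

So a limit $w^\infty$ has a constant Hessian $A>0$ in $y''$. Since $w^\infty\le\psi^\infty=\frac12y''\cdot Ay''$, it has no term linear in $y''$. Hence $\nabla_\theta^2(w^\infty)^*=A^{-1}$. For the original solution we conclude that
\[
\nabla^2_{y''}w\le A,\qquad(\nabla^2_{y''}w)^{-1}\le\nabla_\theta^2w^*\le A^{-1}.
\]
Thus $\nabla_{y''}^2w=A$, and as before $w=\frac12y''\cdot Ay''-\rho(\zeta)$ for some concave $\rho>0$. After a rescaling we may assume $A=I$.

\emph{Step 5: $\rho$ is homogeneous.} The map $\zeta\mapsto s=\nabla\rho$ carries $\ud\zeta$ to $\sigma^{-n-2}\ud s$. Put $\rho^*=\rho-\zeta\cdot\nabla\rho=u(x_1e_1,t)/x_1>0$. Let $P(r)$ and $\Pi(\ell)$ be the integrals of $(\rho-\rho^*)\,\ud\zeta$ over $\mathcal A_r=\{\rho<r\}$ and $\mathcal B_\ell=\{\rho^*<\ell\}$. Integration along rays in $\zeta$ and in $s$ gives
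\[
P=(k+1)\int(r-\rho)_+\ud\zeta,\qquad\Pi=(m+1)\int(\ell-\rho^*)_+\ud\zeta .
\]
Therefore
\[
rP'=(k+2)P+(k+1)\int_{\mathcal A_r}\rho^*,\qquad\ell\Pi'=\Pi+(m+1)\int_{\mathcal B_\ell}\rho^* .
\]
If $\mathcal A_{r_1}$ and $\mathcal B_\ell$ have the same measure, then $\int_{\mathcal A_{r_1}}\rho\le\int_{\mathcal B_\ell}\rho$ and $\int_{\mathcal A_{r_1}}\rho^*\ge\int_{\mathcal B_\ell}\rho^*$. So \eqref{eq:key} holds with $\rho^*\ud\zeta$ in place of $u\,\ud\mu$.

Step 4 of Proposition \ref{prop:mono} now shows that $\cQ$ is nonincreasing, where this time $\alpha_0=1+(k+1)(m+1)/(m-k)$. If $\cQ$ is constant, then $\rho^*$ is a constant multiple of $\rho$, so $\rho$ is homogeneous. In that case $W$ is a power of $(y_1+\frac12|y''|^2)_+$ times a function of $t$. By \eqref{eq:W} and uniqueness for \eqref{eq:phi}, it has the stated form.

Finally, $\cQ$ is invariant under the rescalings with $S_\lambda=\lambda^{1/2}I$. As in Proposition \ref{prop:point}, the limits at $\lambda=0$ and $\lambda=\infty$ have the stated form and the same value of $\cQ$. So $\cQ$ is constant.
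\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $K$ has an interior point $o$, and let $y_j\notin K$ with $V(y_j)\to0$. Move the origin to the point where the segment $[o,y_j]$ meets $\partial K$. Take $e_1$ along the segment, and the other axes in a supporting hyperplane. Since $K$ is strictly convex, Section 3.2 applies with a fixed $\lambda_0$. Choose $\lambda_j$ so that $y_j$ is rescaled to a fixed small multiple of $e_1$. Proposition \ref{prop:par} gives $E(y_j)/V(y_j)\to0$.

So \eqref{eq:small} holds in both cases, and Proposition \ref{prop:rate} improves it to
\be\label{eq:final}
|W(y,t)-\varphi(t)V(y)|\le CV(y)^{1+\delta}\qquad\mbox{for }y\mbox{ near }K,\ t\in F .
\ee
Here and below, constants may depend on $u$.

Normalize at $y$, and interpolate \eqref{eq:final} with the $C^4$ bound of Lemma \ref{lem:int}. This gives $\widetilde W_{tt}(0,0)=\nabla^2\varphi(0)+O(V^{\delta/2})$. By \eqref{eq:W} and \eqref{eq:phi}, the function $g=\det\nabla^2V/V^k$ satisfies $|g-1|\le CV^{\delta/2}$. In the proof of Lemma \ref{lem:int} the matrix $S$ is bounded. So $\|T^{-1}\|\le C/V$, and hence $|\nabla g|\le C/V$. Since $V$ is Lipschitz, these two bounds show that $g$, extended by $1$ on $K$, is H\"older continuous.

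If $K=\{0\}$, then (O4) and \eqref{eq:final} give
\[
W=c_*\varphi(t)|Ay|^{2m/(m-k)}\big(1+O(|y|^{\delta})\big)
\]
locally uniformly in $t$, with a smaller $\delta$. Taking the Legendre transform in $y$ gives (i). The constant $\kappa$ is found by inserting $U=\kappa|x'|^a$ into the dual equation $\det\nabla^2U=(x'\cdot\nabla U-U)^{-k}$.

If $K$ has interior points, (O6) shows that $\partial K$ is $C^{2,\delta}$ and uniformly convex. Let $e_j\to e$ be unit vectors, and let $\varrho_j\to0$. Use orthonormal coordinates centered at the point of $\partial K$ with outer normal $e_j$. Rescale with
\[
\lambda_j=\varrho_j^{\gamma-1},\qquad S_{\lambda_j}=\lambda_j^{1/2}I,\qquad h=\varrho_j^\gamma .
\]
The rescalings converge to the solution of Proposition \ref{prop:par} with $\det A=G_K(e)$. The partial Legendre transform of this solution is
\[
u^\infty=\frac{x''\cdot A^{-1}x''}{2x_1}+b\,\varphi(t)^{1-\gamma}x_1^\gamma,\qquad b^{k+1}\gamma(\gamma-1)^{k+1}=\det A,
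\]
where $b$ is again found from the dual equation. Therefore
\[
\varrho_j^{-\gamma}\big(u(\varrho_je_j,t)-\varrho_jh_K(e_j)\big)\to u^\infty(e_1,t)=b\,\varphi(t)^{1-\gamma}
\]
locally uniformly in $t$. This is (ii).
\end{proof}

\begin{proof}[Proof of Remark \ref{rem:occur}]
Put masses $\mathbf c\in(0,\infty)^{k+1}$ at the vertices of a $k$-simplex $\{0\}\times F$. Let $u_{\mathbf c}$ be the entire solution asymptotic to $|x|^2/2$ \cite{JX}. It depends continuously on $\mathbf c$ and tends to $|x|^2/2$ as $\mathbf c\to0$ \cite[Section 4]{MR}. So the set $\mathcal M$ of $\mathbf c$ for which the simplex is a singular face is closed and omits all small $\mathbf c$. By \cite[Theorem 1.1 and Remark 3.1]{MR}, $\mathcal M$ contains points of type (ii). In particular it has boundary points.

Suppose that a boundary point $\mathbf c$ is of type (ii), and take $\mathbf c_j\notin\mathcal M$ tending to $\mathbf c$. Subtract affine functions so that the solutions $u_j$ vanish at the vertices and converge to the normalized $u_{\mathbf c}$. For $y$ in a small ball inside $K$, the section $\{u_j<y\cdot x'\}$ is nonempty, is uniformly bounded, and contains no masses. Its depth $v_j(y)>0$ tends to $0$ uniformly. As in Lemma \ref{lem:zero}, $\det\nabla^2v_j\ge cv_j^k$. This contradicts (O2). So every boundary point of $\mathcal M$ is of type (i).
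\end{proof}

\end{document}
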